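# Self-adjointness and spectral decomposition on pseudo-Riemannian locally symmetric spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G/H$ be a reductive symmetric space and let $\Gamma$ be any discontinuous group for it. We prove that the formally self-adjoint invariant differential operators are essentially self-adjoint on $\Gamma\backslash G/H$ and have a unique joint spectral decomposition. Under Flensted-Jensen's rank condition, the discrete spectrum is always infinite. We also prove that the wave operator of every closed locally symmetric Lorentzian manifold is essentially self-adjoint. The main tool is an $L^2$ bound for Poincaré series that uses only proper discontinuity.

## 1. Introduction

Kath and Kraus [KaKr] computed the spectrum of the cubic Dirac operator on compact quotients of the oscillator group. They did so by decomposing its square, the wave operator, using a group that acts transitively on the quotient.

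A general pseudo-Riemannian locally symmetric space has no such action, and its Laplacian $\Box$ is not elliptic. The basic question is then whether it has a well-defined spectral theory at all. For $\Gamma\backslash G/H$ this question goes back to Kobayashi in the 1990s; see [Ko, §5], [KK2, Questions 1.1] and [MO, §1]. Compactness alone is not enough. Colin de Verdière and Le Bihan [CL] showed that $\Box$ is not essentially self-adjoint on a generic Lorentzian 2-torus. They conjectured that, on closed manifolds, essential self-adjointness is equivalent to geodesic completeness.

### Previous results

Suppose that $H$ is noncompact.

* Essential self-adjointness is classical for the Casimir operator on $\Gamma\backslash G$. For symmetric spaces with $\Gamma=\{e\}$ it is due to van den Ban [vdB].
* A quotient is *standard* if $\Gamma$ lies in a reductive subgroup $L$ acting properly on $G/H$. Kassel and Kobayashi [KK2] proved essential self-adjointness and a spectral decomposition for standard quotients with $G_{\mathbb C}/H_{\mathbb C}$ spherical under $L_{\mathbb C}$. They also treated certain standard quotients of group manifolds.
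* Mehdi and Olbrich [MO] treated compact standard quotients of their Type I, and some of Type II. For general compact quotients they record both existence and uniqueness of a spectral decomposition as open [MO, §1.3].
* Kassel and Kobayashi [KK1] proved that the discrete spectrum is infinite if the rank condition holds and $\Gamma$ is *sharp*, a quantitative form of properness. Cocompact groups are sharp [KT]. Kannaka [Ka] treated some non-sharp groups acting on $\mathrm{AdS}^3$.

### New results

Let a connected Lie group $G$ act smoothly on a manifold $X$, preserving a smooth positive density. The main example is $X=G/H$. A *discontinuous group* is a discrete subgroup $\Gamma\subset G$ acting properly discontinuously and freely on $X$. Put $M=\Gamma\backslash X$ and $\pi(g)f(x)=f(g^{-1}x)$.

Let $\mathbb D(X)$ be the algebra of $G$-invariant differential operators on $X$. Each $D\in\mathbb D(X)$ descends to an operator $D_M$ with domain $C_c^\infty(M)$. Let $Z(\mathfrak g)$ be the centre of $U(\mathfrak g_{\mathbb C})$.

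Call a subalgebra $\mathcal A\subset\mathbb D(X)$ *admissible* if it is commutative, is closed under formal adjoints, contains $\pi(Z(\mathfrak g))$, and is a finitely generated module over $\pi(Z(\mathfrak g))$. There are two main examples.

* The algebra $\pi(Z(\mathfrak g))$ itself. On a reductive homogeneous space it contains the Laplacian of the standard metric.
* The whole algebra $\mathbb D(X)$, when $X$ is a reductive symmetric space [vdB] or, more generally, a spherical reductive homogeneous space [Kp].

Let $\widehat{\mathcal A}$ be the space of characters $\lambda$ of $\mathcal A$ with $\lambda(D^*)=\overline{\lambda(D)}$.

**Theorem A.** *Suppose that $\mathfrak g$ is reductive. Let $\Gamma$ be any discontinuous group and let $\mathcal A$ be admissible.*

1. *For every formally self-adjoint $D\in\mathcal A$, the operator $D_M$ is essentially self-adjoint in $L^2(M)$.*
2. *There is a unique projection-valued measure $E$ on $\widehat{\mathcal A}$ with $\overline{D_M}=\int\lambda(D)\,dE(\lambda)$ for all such $D$.*
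3. *Every $v\in C_c^\infty(M)$ is an integral of joint eigendistributions of $\mathcal A$, with a Plancherel formula.*

The group $\Gamma$ need not be standard, sharp, cocompact or finitely generated. The centre of $G$ may be infinite.

**Theorem B.**

1. *Let $X=G/H$ be a symmetric space of positive dimension, with $G$ connected, linear and reductive. Let $K$ be a maximal compact subgroup stable under the involution. If $\operatorname{rank}G/H=\operatorname{rank}K/(K\cap H)$, then $\mathbb D(X)$ has infinitely many joint eigenvalues in $L^2(\Gamma\backslash X)$ for every discontinuous group $\Gamma$.*
2. *Let $X=\{(x,y)\in\mathbb R^p\times\mathbb R^{q+1}:|x|^2-|y|^2=-1\}$ with metric $|dx|^2-|dy|^2$, where $p\ge2$ and $q\ge1$. For every discontinuous group $\Gamma\subset O(p,q+1)$,*
$$\operatorname{spec}\overline{\Box_M}\subset(-\infty,0]\cup\{k(k+p+q-1):k=1,2,\dots\}.$$
*Infinitely many of these positive numbers are eigenvalues.*

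The case $q=1$ of part 2 is anti-de Sitter space.

**Theorem C.** *Let $M$ be a connected pseudo-Riemannian locally symmetric manifold. Then $\Box$ is essentially self-adjoint on $C_c^\infty(M)$ in each of the following cases:*

1. *$M$ is geodesically complete and its Ricci tensor is nondegenerate;*
2. *$M$ is closed and Lorentzian.*

Closed locally symmetric Lorentzian manifolds are geodesically complete [AH]. Part 2 therefore proves the Colin de Verdière–Le Bihan conjecture for all their wave operators.

### The idea

Pointwise bounds on Poincaré series require orbit counting, and orbits of discontinuous groups can grow arbitrarily fast [Ka]. We show that an exponential bound nevertheless always holds in $L^2(M)$. This lets us transport rapidly decaying analytic vectors from $G$ to $M$, although $G$ does not act on $M$.

## 2. An $L^2$ bound for Poincaré series

Fix a left-invariant Riemannian metric on $G$, with volume $dg$. Put $|g|=d(e,g)$ and $B=\{|g|\le1\}$. Then $B=B^{-1}$ and $B^n=\{|g|\le n\}$. Throughout, $c$ denotes a positive constant that may change from line to line.

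Since $B^2$ is covered by finitely many left translates of $B$, the set $B^n$ is covered by at most $e^{cn}$ left translates of $B$. By symmetry, the same holds for right translates.

Define $P:C_c(X)\to C_c(M)$ by $Pf(\Gamma x)=\sum_{\gamma}f(\gamma x)$. It maps $C_c^\infty(X)$ onto $C_c^\infty(M)$ and satisfies $D_MP=PD$. Unfolding gives
$$\langle Pf_1,Pf_2\rangle_{L^2(M)}=\sum_{\gamma\in\Gamma}\langle\pi(\gamma)f_1,f_2\rangle_{L^2(X)}.\tag{1}$$

The condition we need is the following.

> **(E)** For each $f\in C_c(X)$ there is $c$ such that $\|P\pi(g)f\|_{L^2(M)}\le c\,e^{c|g|}$ for all $g\in G$.

**Lemma 1.** *Let $G$ be the product of a connected group with reductive Lie algebra and a Euclidean motion group $\mathbb R^k\rtimes SO(k)$, $k\ge0$. There is a compact set $Q\ni e$ with the following property. For each compact $U\subset G$ there is a compact $U'\subset G$ such that*
$$\gamma U\subset U'\gamma Q\qquad\text{for all }\gamma\in G.$$

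*Proof.* The property passes to products. For the motion group take $Q=SO(k)$. If $t$ is a translation and $q\in Q$, then $\gamma tq=(\gamma t\gamma^{-1})\gamma q$, and $\gamma t\gamma^{-1}$ is a translation of the same length as $t$.

Now let $\mathfrak g$ be reductive and let $Z$ be the centre of $G$. Let $K$ be the preimage of a maximal compact subgroup of the semisimple group $G/Z$. The Cartan and Iwasawa decompositions lift to $G=K\overline{A^+}K$ and to a homeomorphism $NA\times K\to G$. We take $N$ to correspond to the negative roots. Then $apa^{-1}$ stays in a compact set when $a\in\overline{A^+}$ and $p$ stays in a compact subset of $NA$. Choose a compact set $Q\subset K$ with $e\in Q$ and $K=ZQ$.

Write $\gamma=k_1ak_2$. Moving a central factor into $k_1$, we may assume $k_2\in Q$. For $u\in U$, write
$$k_2u=pk\quad(p\in NA,\ k\in K),\qquad k_2^{-1}k=\zeta q\quad(\zeta\in Z,\ q\in Q).$$
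The elements $p,k,\zeta$ lie in compact sets that depend only on $U$. We have
$$\gamma u=k_1apk=\big[\zeta\,k_1(apa^{-1})k_1^{-1}\big]\,\gamma q.$$
Conjugation by $k_1$ equals conjugation by an element of $Q$. Hence the bracket lies in a compact set that depends only on $U$. ∎

**Proposition 2.** *For $G$ as in Lemma 1, every discontinuous group satisfies (E).*

*Proof.* Lemma 1 with $U=QB$ gives an integer $m$ with $\gamma QB\subset B^m\gamma Q$ for all $\gamma$. By induction, $\gamma QB^n\subset B^{mn}\gamma Q$. Thus, for $|g|\le n$,
$$g^{-1}\gamma g\in B^{(m+1)n}\gamma Q.$$
Let $C=\operatorname{supp}f$. Invariance of the volume gives
$$\operatorname{vol}(\gamma gC\cap gC)=\operatorname{vol}(g^{-1}\gamma gC\cap C)\le\operatorname{vol}\big(\gamma QC\cap B^{(m+1)n}C\big).$$
The compact set $QC$ does not depend on $g$. By proper discontinuity, there is $N_0$ such that each point of $X$ lies in at most $N_0$ of the sets $\gamma QC$. Summing over $\gamma$ and using (1), we obtain
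$$\|P\pi(g)f\|^2\le N_0\|f\|_\infty^2\operatorname{vol}\big(B^{(m+1)n}C\big)\le N_0\|f\|_\infty^2\,e^{cn}\operatorname{vol}(BC).\qquad∎$$

## 3. Self-adjointness

**Proposition 3.** *Let $G$ be any connected Lie group. Assume (E), and let $\mathcal A$ be admissible. If $D_1,D_2\in\mathcal A$ are formally self-adjoint, then the closures $\bar D_i$ of $(D_i)_M$ are self-adjoint, and their unitary groups commute.*

The proof combines Nelson's construction of analytic vectors [Ne] with the finite propagation method of Cheeger, Gromov and Taylor [CGT].

*Proof.* **Step 1: weighted estimates on $G$.** For $a\ge0$ put $\|\phi\|_a=\|e^{a|\cdot|}\phi\|_{L^2(G)}$. Let $\mathcal S$ be the Fréchet space of smooth functions $\phi$ such that $\|Y\phi\|_a<\infty$ for all $a$ and all left-invariant differential operators $Y$. Cutoffs of the form $1_{B^n}*\chi$, with $\chi\in C_c^\infty(G)$ fixed, have left-invariant derivatives bounded uniformly in $n$. Hence $C_c^\infty(G)$ is dense in $\mathcal S$.

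Let $\Delta\ge0$ be the Laplacian of the complete Riemannian manifold $G$. If $Y$ is left-invariant of order at most $2m$, then for smooth $\phi$,
$$\|Y\phi\|_a\le c\,(\|\Delta^m\phi\|_a+\|\phi\|_a).\tag{2}$$
Indeed, the interior elliptic estimate on $gB\subset gB^2$ has a constant independent of $g$. Square it and integrate against $e^{2a|g|}dg$.

The operator $\cos(s\sqrt\Delta)$ is an $L^2$ contraction and propagates supports by at most $|s|$. Decomposing $G$ into the shells $j\le|g|<j+1$ gives
$$\|\cos(s\sqrt\Delta)\phi\|_a^2\le(2|s|+3)\,e^{2a(|s|+2)}\|\phi\|_a^2.$$
Let $h(x)$ be $e^{-x^{4m}}$ or $x^{2m}e^{-x^{4m}}$, where $m\ge1$. Shifting the contour shows that $\hat h$ decays faster than every exponential. Therefore
$$h(\varepsilon\sqrt\Delta)=\frac1{2\pi}\int\hat h(s)\cos(s\varepsilon\sqrt\Delta)\,ds$$
is bounded for $\|\cdot\|_a$, uniformly in $0<\varepsilon\le1$.

Put $S_t=\exp(-t\Delta^{2m})$. Taking $\varepsilon=t^{1/(4m)}$ and using (2), we get
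$$\|S_t\phi\|_a\le c\|\phi\|_a,\qquad\|YS_t\phi\|_a\le c\,t^{-1/2}\|\phi\|_a\tag{3}$$
for $0<t\le1$ and $\operatorname{ord}Y\le2m$.

Since $S_t$ commutes with all powers of $\Delta$, estimate (2) shows that it acts continuously on $\mathcal S$. Moreover, for $\phi\in\mathcal S$ we have $\|S_t\phi-\phi\|_a\to0$ as $t\to0$. This follows from convergence in $L^2$, from (3), and from $\|\cdot\|_a^2\le\|\cdot\|_0\|\cdot\|_{2a}$.

Let $\ell$ be the left regular representation of $G$. For $z\in Z(\mathfrak g)$, the differential operator $\ell(z)$ is left-invariant because $z$ is central. It commutes with $S_t$ on $\mathcal S$, because $S_t$ commutes with every $\ell(g)$.

**Step 2: transfer to $M$.** For $f\in C_c^\infty(X)$ and $\phi\in\mathcal S$, define
$$T_f\phi=\int_G\phi(g)\,P\pi(g)f\,dg\in L^2(M).$$
By (E) and the exponential bound on the volume of balls in $G$, we have $\|T_f\phi\|\le c\|\phi\|_a$ for $a$ large, depending on $f$.

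If $\phi$ has compact support, then $T_f\phi=P\pi(\phi)f\in C_c^\infty(M)$. In that case, for $D\in\mathcal A$ and $z\in Z(\mathfrak g)$,
$$\overline{D_M}\,T_f\phi=T_{Df}\phi,\qquad T_{\pi(z)f}\phi=T_f(\ell(z)\phi).\tag{4}$$
By density, $T_f\phi$ lies in the domain of $\overline{D_M}$ for every $\phi\in\mathcal S$, and (4) still holds.

**Step 3: analytic vectors.** Let $R_1=1,R_2,\dots,R_k$ generate $\mathcal A$ as a module over $\pi(Z(\mathfrak g))$. Write $D_iR_j=\sum_l\pi(z_{ijl})R_l$, and choose $m$ so that every $z_{ijl}$ has order at most $2m$. Each product $D_{i_1}\cdots D_{i_n}$ is then a sum of at most $k^n$ terms $\pi(z_1\cdots z_n)R_l$, where the factors $z_\nu$ are among the $z_{ijl}$.

Let $v=T_fS_t\psi$, with $\psi\in C_c^\infty(G)$ and $0<t\le1$. We have
$$\ell(z_1\cdots z_n)S_t\psi=\big(\ell(z_1)S_{t/n}\big)\cdots\big(\ell(z_n)S_{t/n}\big)\psi.$$
Choose $a$ large enough for all the maps $T_{R_lf}$. Then (3) and (4) give
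$$\|\bar D_{i_1}\cdots\bar D_{i_n}v\|\le c^{\,n+1}n^{n/2},\tag{5}$$
with $c$ independent of $n$.

The vectors $v$ are dense in $L^2(M)$. Indeed, $v\to P\pi(\psi)f$ as $t\to0$, and $P\pi(\psi)f\to Pf$ as $\psi$ runs through an approximate identity. By (5), they are analytic vectors for the closed symmetric operators $\bar D_i$. Nelson's theorem [Ne] says that a closed symmetric operator with a dense set of analytic vectors is self-adjoint.

Finally, (5) shows that $e^{is_1\bar D_1}e^{is_2\bar D_2}v$ is given by its absolutely convergent double power series. By (4), the operators $\bar D_1$ and $\bar D_2$ commute on every $T_f\phi$. Hence the two unitary groups commute. ∎

**Proof of Theorem A.** Part 1 follows from Propositions 2 and 3.

Since $\mathfrak g$ is reductive, $Z(\mathfrak g)$ is finitely generated. So $\mathcal A$ is generated by finitely many formally self-adjoint operators $D_1,\dots,D_r$. By Proposition 3, their closures have a unique joint spectral measure $E$ on $\mathbb R^r$.

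For a real polynomial $p$, the self-adjoint operator $\int p\,dE$ extends $p(D_1,\dots,D_r)_M$. By part 1, it is the closure of that operator. Applying this to the relations among the $D_j$ shows that $E$ is supported on $\widehat{\mathcal A}\subset\mathbb R^r$. This proves part 2.

Write the corresponding direct integral as $L^2(M)=\int^\oplus\mathcal H_\lambda\,d\mu(\lambda)$, with $\mathcal H_\lambda\neq0$ almost everywhere. The space $C_c^\infty(M)$ is nuclear and separable. The Gelfand–Kostyuchenko theorem [Be, §1] therefore gives continuous maps $\alpha_\lambda:C_c^\infty(M)\to\mathcal H_\lambda$ such that $(\alpha_\lambda v)_\lambda$ represents $v$. For almost every $\lambda$, the map $\alpha_\lambda$ has dense range and satisfies $\alpha_\lambda D_M=\lambda(D)\alpha_\lambda$ for all $D\in\mathcal A$. Thus
$$\|v\|^2=\int\|\alpha_\lambda v\|^2\,d\mu(\lambda),\qquad v=\int\alpha_\lambda^*\alpha_\lambda v\,d\mu(\lambda),\tag{6}$$
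and $\alpha_\lambda^*\alpha_\lambda v$ is a joint eigendistribution with character $\lambda$. ∎

## 4. The spectrum

In this section $G$ is connected, linear and reductive, and $K$ is a maximal compact subgroup. Let $e_K$ be the normalized Haar measure of $K$, and put $m_g=e_K*\delta_g*e_K$. After averaging over $K$, the exponential factor in (E) disappears.

**Lemma 4.** *If $F\in C_c(X)$ is $K$-invariant, then $\|P\pi(m_g)F\|\le\|PF\|$ for all $g\in G$.*

*Proof.* On $K$-invariant functions in $C_c(X)$, consider the positive semidefinite form
$$[F_1,F_2]=\langle PF_1,PF_2\rangle=\sum_\gamma\langle\pi(m_\gamma)F_1,F_2\rangle.$$
Since $(G,K)$ is a Gelfand pair, $m_\gamma*m_g=m_g*m_\gamma$. Hence $[\pi(m_g)F_1,F_2]=[F_1,\pi(m_{g^{-1}})F_2]$.

Put $T=\pi(m_{g^{-1}}*m_g)$ and $b_j=[T^jF,F]$. Then $b_0=\|PF\|^2$ and $b_1=\|P\pi(m_g)F\|^2$. The Cauchy–Schwarz inequality gives $b_j^2\le b_0b_{2j}$, so we may assume $b_0>0$. Iterating, we get $(b_1/b_0)^{2^j}\le b_{2^j}/b_0$.

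On the other hand, $T$ is a contraction of $L^1(X)$, so $|b_j|\le\|F\|_{L^1(X)}\|PF\|_\infty$ for all $j$. Therefore $b_1\le b_0$. ∎

We also need a standard consequence of the Langlands classification. Let $\mathfrak g=\mathfrak k\oplus\mathfrak p$ be the Cartan decomposition, with involution $\theta$. Fix an invariant form that is negative definite on $\mathfrak k$ and positive definite on $\mathfrak p$, and use it to identify spaces with their duals. For a $\theta$-stable Cartan subalgebra $\mathfrak c$, the real form $\mathfrak c_{\mathbb R}=i(\mathfrak c\cap\mathfrak k)\oplus(\mathfrak c\cap\mathfrak p)$ of $\mathfrak c_{\mathbb C}$ is Euclidean.

**Lemma 5.** *Given $b_0>0$, there are a constant $b$ and finitely many pairs $(V,\Lambda)$, with $V\subset\mathfrak c_{\mathbb R}$ a subspace and $\Lambda\subset V^\perp$ a lattice, with the following property. Let $\Phi\ne0$ be a smooth, left and right $K$-finite eigenfunction of $Z(\mathfrak g)$ in $L^2(G,e^{-b_0|g|}dg)$. Then every parameter of its infinitesimal character lies in the closed set*
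$$\mathcal B=\bigcup_{(V,\Lambda)}\big(\Lambda+\{\nu\in V_{\mathbb C}:|\operatorname{Re}\nu|\le b\}\big).$$

*Proof.* By [HC, Theorem 1], $\Phi=\beta_1*\Phi*\beta_2$ for some $\beta_i\in C_c^\infty(G)$. Hence all left and right derivatives of $\Phi$ are $O(e^{b_0|g|})$.

The right derivatives of $\Phi$ form a $(\mathfrak g,K)$-module of finite length. Choose an irreducible submodule. Evaluation at $e$ is a $K$-finite functional on it, and is nonzero by analyticity. All $K$-finite matrix coefficients of this submodule are therefore derivatives of $\Phi$, and so are $O(e^{b_0|g|})$.

Realize the submodule as a Langlands quotient, with a tempered representation of a Levi factor and a continuous parameter $\nu$ [Kn, Theorem 8.54]. By Langlands' limit formula [Kn, Lemma 7.23], some matrix coefficient is asymptotic to a nonzero multiple of $e^{t(\nu-\rho)(Y)}$ along $\exp(tY)$, where $Y=\operatorname{Re}\nu$. This bounds $|\operatorname{Re}\nu|$ in terms of $b_0$.

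The tempered representation embeds in one that is unitarily induced from a discrete series representation. So, on some $\theta$-stable Cartan subalgebra $\mathfrak t\oplus\mathfrak a$, the infinitesimal character has a parameter $\nu_0+\nu'$. Here $2\nu_0$ lies in the character lattice of the torus $\exp\mathfrak t$, and $\nu'\in\mathfrak a_{\mathbb C}$ satisfies $\operatorname{Re}\nu'=\operatorname{Re}\nu$. There are finitely many conjugacy classes of Cartan subalgebras, and the Weyl group is finite. Conjugating to $\mathfrak c_{\mathbb C}$ proves the lemma. ∎

### Proof of Theorem B(1)

Write $\mathfrak g=\mathfrak h\oplus\mathfrak q$. The rank condition provides a maximal abelian subspace $\mathfrak j\neq0$ of $\mathfrak q$ that is contained in $\mathfrak k$. Extend it to a $\theta$-stable Cartan subalgebra $\mathfrak c$.

We use the Harish-Chandra isomorphism $D\mapsto p_D$ from $\mathbb D(X)$ onto $\mathbb C[\mathfrak j_{\mathbb C}]^W$, where $W$ is the Weyl group of $\mathfrak j$ (see [vdB], [KK1]). With a suitable sign convention it has two properties.

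* The character $D\mapsto p_D(\xi)$ restricts on $Z(\mathfrak g)$ to the infinitesimal character $\xi+\rho_0$, where $\rho_0\in\mathfrak c_{\mathbb R}$ is fixed.
* The degree of $p_D$ is the order of $D$. Up to $\xi\mapsto-\xi$, its top homogeneous part is the principal symbol of $D$ at the base point $o$, restricted to $\mathfrak j$.

Let $\Sigma\subset\mathfrak j_{\mathbb C}$ be the preimage of $\operatorname{supp}E\subset\mathfrak j_{\mathbb C}/W$.

**Claim 1: $\Sigma+\rho_0\subset\mathcal B$.** Choose $b_0$ with $\int_Ge^{-b_0|g|}dg<\infty$. Let $f\in C_c^\infty(X)$ be $K$-finite, and choose a $K$-finite function $\kappa$ on $K$ with $\pi(\kappa)f=f$. If $F\in C_c(X)$ is $K$-invariant and $F\ge|f|$, then
$$|\pi(\kappa)\pi(g)f|\le\|\kappa\|_\infty\,\pi(m_g)F.$$
By Lemma 4, $\|P\pi(\kappa)\pi(g)f\|$ is bounded in $g$. By (6) and Fubini's theorem,
$$\int_G\|\alpha_\lambda P\pi(\kappa)\pi(g)f\|^2e^{-b_0|g|}\,dg<\infty$$
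for almost every $\lambda$.

Let $f$ range over a countable set for which the functions $Pf$ are dense in $L^2(M)$. For almost every $\lambda$, one of them has $w=\alpha_\lambda Pf\ne0$. Lemma 5 then applies to $\Phi(g)=\langle\alpha_\lambda P\pi(\kappa)\pi(g)f,w\rangle$, whose infinitesimal character is $\lambda\circ\pi$. Since $\mathcal B$ is closed, the claim follows.

**Claim 2: for each $\eta\in\mathfrak j$ there are $\xi_n\in\Sigma$ and $\tau_n\to\infty$ with $\xi_n/\tau_n\to i\eta$.** Let $p_1,\dots,p_r$ be homogeneous generators of $\mathbb C[\mathfrak j_{\mathbb C}]^W$, of degrees $d_j$. Let $D_j$ be the corresponding operators.

Choose a real function $\varphi$ near $\Gamma o$ whose differential there is $\pm\eta$, with the sign given by the convention above. Put $v_\tau=e^{i\tau\varphi}v$, where $v\in C_c^\infty(M)$ has norm one. Given $\varepsilon>0$, take the support of $v$ close enough to $\Gamma o$. Then, for all large $\tau$,
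$$\int\sum_j|p_j(\xi/\tau)-p_j(i\eta)|^2\,d\langle E(\xi)v_\tau,v_\tau\rangle=\sum_j\big\|\big(\tau^{-d_j}D_j-p_j(i\eta)\big)v_\tau\big\|^2<\varepsilon.$$
So the integrand is less than $\varepsilon$ at some point of $\Sigma$. The map $(p_1,\dots,p_r)$ induces a homeomorphism $\mathfrak j_{\mathbb C}/W\to\mathbb C^r$, and the claim follows.

**Conclusion.** Choose $\eta\ne0$ such that $i\eta\notin V^\perp$ for each of the finitely many $V$ with $i\mathfrak j\not\subset V^\perp$. Consider the open set
$$\mathcal O=\{\xi\in\mathfrak j_{\mathbb C}:|\xi/\tau-i\eta|<\varepsilon\text{ for some }\tau>\tau_0\}.$$
Take $\varepsilon$ small and $\tau_0$ large. For $\xi\in\mathcal O$, the projection of $\operatorname{Re}\xi+\rho_0$ to each of those $V$ then has norm greater than $b$.

By Claim 1, every $\xi\in\Sigma\cap\mathcal O$ must therefore come from a pair $(V,\Lambda)$ with $i\mathfrak j\subset V^\perp$. Projecting to $V^\perp$ gives $\xi\in\Lambda-\operatorname{pr}_{V^\perp}\rho_0$. Hence $\Sigma\cap\mathcal O$ is discrete. By Claim 2, it is unbounded.

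Thus $\operatorname{supp}E$ has infinitely many isolated points. Each of them is an atom of $E$, and hence a joint eigenvalue. ∎

### Proof of Theorem B(2)

Essential self-adjointness descends from a finite cover, because $L^2$ solutions of $\Box u=\pm iu$ lift to the cover. Approximate eigenfunctions also lift. To prove the spectral inclusion, we may therefore assume $\Gamma\subset G=SO_0(p,q+1)$.

Put $d=p+q-1$ and use coordinates $(x,y)=(\omega\sinh r,\eta\cosh r)$, with $\omega\in S^{p-1}$ and $\eta\in S^q$. The volume density is $\sinh^{p-1}r\cosh^qr$, and
$$\Box=\partial_r^2+\big((p-1)\coth r+q\tanh r\big)\partial_r+\frac{\Delta_\omega}{\sinh^2r}-\frac{\Delta_\eta}{\cosh^2r},$$
where $\Delta_\omega,\Delta_\eta\le0$ are the Laplacians of the spheres.

Let $a_R$ be the boost that multiplies $y_1\pm x_1$ by $e^{\pm R}$. Suppose that $R\le r\le R+1$ and that $\omega,\eta$ are within $e^{-R}$ of the first basis vectors. Then $y_1+x_1\asymp e^R$, and all coordinates other than $x_1,y_1$ are $O(1)$. The equation of $X$ gives $y_1-x_1=O(e^{-R})$. Hence $a_R^{-1}(x,y)$ lies in a fixed compact set.

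Choose a $K$-invariant function $F\in C_c(X)$ with $F\ge0$ and $F=1$ on that compact set. Averaging over $K$ gives
$$\pi(m_{a_R})F\ge c\,e^{-dR}\quad\text{on }\{R\le r\le R+1\}.$$

Fix a nonzero function $\beta\in C_c^\infty(0,1)$ with $\beta\ge0$. Let $Y(\omega,\eta)$ range over an orthonormal basis of products of real spherical harmonics, and put
$$f_{Y,R}=e^{-dR}\beta(r-R)\,Y,\qquad R=1,2,\dots$$
By Lemma 4, $\|Pf_{Y,R}\|$ is bounded in $R$. By (6), for almost every $\lambda$ and every $Y$,
$$\sum_RR^{-2}\|\alpha_\lambda Pf_{Y,R}\|^2<\infty.\tag{7}$$

Suppose that such a $\lambda$ has $\lambda(\Box)=s(s+d)$, with $s>0$ and $s\notin\mathbb Z$. For a suitable $w$, the formula $u(f)=\langle\alpha_\lambda Pf,w\rangle$ defines a nonzero eigendistribution on $X$. For some $(a,b)$, its component of spherical harmonic degrees $(a,b)$ is nonzero. This component is smooth, because it is an eigendistribution of the elliptic operator $\Box+2\Delta_\eta$.

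Its radial coefficients are therefore multiples of the solution that is regular at $r=0$, namely
$$\tanh^ar\,\cosh^sr\;{}_2F_1(A_1,A_2;A_3;\tanh^2r),$$
where
$$A_1=\tfrac{a+b-s}2,\qquad A_2=\tfrac{a-b-s-q+1}2,\qquad A_3=a+\tfrac p2.$$
We have $A_3-A_1-A_2=s+d/2>0$. Since $s\notin\mathbb Z$, neither $A_3-A_1$ nor $A_3-A_2$ is an integer. By Gauss's formula, ${}_2F_1(A_1,A_2;A_3;1)$ is finite and nonzero. Hence $|u(f_{Y,R})|\asymp e^{sR}$ as $R\to\infty$ for some $Y$. This contradicts (7) and proves the inclusion.

Finally, test functions $e^{i\tau\varphi}v$ with $d\varphi$ timelike show that $\Box_M$ is unbounded above. Its positive spectrum is therefore infinite. It consists of isolated points, which are eigenvalues. ∎

## 5. Proof of Theorem C

In both cases $M$ is complete, in case 2 by [AH]. So $M=\Gamma\backslash X$ with $X$ a simply connected symmetric space. The isotropy group in $\operatorname{Isom}(X)$ is the algebraic group preserving the metric and the curvature tensor at a point. Hence $\operatorname{Isom}(X)$ has finitely many components. Passing to a finite cover, we may assume $\Gamma\subset G=\operatorname{Isom}_0(X)$.

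Write $\mathfrak g=\mathfrak h\oplus\mathfrak q$. The metric on $\mathfrak q$ extends uniquely to a nondegenerate invariant form on the ideal $[\mathfrak q,\mathfrak q]\oplus\mathfrak q$ with orthogonal summands [CP]. By uniqueness, this form is $G$-invariant. Its Casimir element lies in $Z(\mathfrak g)$ and acts on $X$ as $\Box$. By Proposition 3, it suffices to prove (E).

The Ricci tensor is $-\frac12$ times the Killing form restricted to $\mathfrak q$. If it is nondegenerate, the kernel of the Killing form is an ideal contained in $\mathfrak h$, and so it is zero. Thus $G$ is semisimple, and Proposition 2 proves part 1.

Now let $M$ be closed and Lorentzian. By the classification of Cahen and Wallach [CW], $X$ has one of the following forms, where $S'$ is a Riemannian symmetric space without Euclidean factor:

* **(a)** a semisimple symmetric space times a Euclidean space;
* **(b)** $X_0\times S'$, where $X_0=\mathbb R^{d+2}$ has metric $2\,du\,dv+\langle Rx,x\rangle du^2+|dx|^2$ and $R\ne0$ is a symmetric matrix, possibly singular;
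* **(c)** $\mathbb R^{d,1}\times S'$.

In each case the Ricci endomorphism is invertible on one factor and nilpotent on the other, so $G$ splits accordingly. Proposition 2 settles case (a).

Since $M$ is compact, in cases (b) and (c) it suffices to prove the following bound. For each compact $C\subset X$,
$$\#\{\gamma\in\Gamma:\gamma x\in B^nC\}\le e^{cn}\qquad(x\in C,\ n\ge1).\tag{8}$$
Indeed, taking $C\supset\operatorname{supp}f$ with $\Gamma C=X$, this gives (E) even in the supremum norm.

### Case (b)

The isometry group is described in [KO] for invertible $R$. The description holds for every $R\neq0$: the stabilizer of the curvature tensor preserves $\pm\partial_v$, and is the semidirect product of the null rotations with a compact group.

Thus $G=N\rtimes L$, where $N$ is a Heisenberg group and $L$ is connected. The stabilizer of the base point $o$ is $A\rtimes K_1$, where $K_1$ is compact and $A\cong\mathbb R^d$ is an abelian subgroup of $N$. Let $A_r$ be the Euclidean ball of radius $r$ in $A$.

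The group $A$ acts properly and cocompactly on the right on $Y=\Gamma\backslash G$. Choose $m$ with $C\subset B^mo$ and $K_1\subset B^m$. Choose a compact set $Y_0\subset Y$ that contains the image of $B^m$ and whose interior meets every $A$-orbit. We claim that
$$Y_0B^n\subset Y_0A_{e^{cn}}.\tag{9}$$

Consider the chain
$$G_0=G\ \triangleright\ G_1=N\ \triangleright\ G_2=A\cdot Z(N)\ \triangleright\ G_3=A.$$
Give each $G_i$ the word length defined by a compact symmetric neighbourhood $B_i$ of $e$, with $B_0=B$. Choose $r$ with $Y_0B_i\subset Y_0A_r$ for $i=0,1,2$.

Let $y\in Y_0$ and $g=b_1\cdots b_k\in B_i^k$. Choose $a_1,\dots,a_k\in A_r$ successively so that $yb_1a_1\cdots b_ja_j\in Y_0$ for each $j$. Put $g'=b_1a_1\cdots b_ka_k$. Then
$$yg=(yg')(g'^{-1}g),\qquad yg'\in Y_0.$$
The element $g'^{-1}g$ lies in $G_{i+1}$, because $G_{i+1}$ is normal in $G_i$ and contains $A$. Its length in $G_i$ is at most $ck$.

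The inclusion $N\subset N\rtimes L$ distorts lengths at most exponentially, since $\|\operatorname{Ad}g\|\le e^{c|g|}$. The next two inclusions distort lengths at most quadratically and linearly, respectively. Applying the construction for $i=0,1,2$ in turn proves (9).

Now let $x=x_0o$ with $x_0\in B^m$, and suppose $\gamma x\in B^nC$. Then $\gamma x_0=ba$ with $b\in B^{n+2m}$ and $a\in A$. By (9), $\Gamma b\in Y_0A_{e^{cn}}$, while $\Gamma ba=\Gamma x_0\in Y_0$. Properness of the $A$-action gives $|a|\le e^{cn}$.

Hence $\gamma x_0\in B^{n+2m}A_{e^{cn}}$. This set is covered by $e^{cn}$ right translates of $B$. Each such translate contains at most $\#(\Gamma\cap B^2)$ points of $\Gamma x_0$. This proves (8).

### Case (c)

Put $V=\mathbb R^{d,1}$. Let $S$ be the noncompact factor of $S'$, and let $G_S=\operatorname{Isom}_0(S)$. The group $\Gamma$ acts properly and cocompactly on $V\times S$, with finite kernel. To prove (8), we may replace $\Gamma$ by its image in $\operatorname{Isom}(V)\times G_S$.

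**Lemma 6.** *The projection of $\Gamma$ to $G_S$ is discrete.*

*Proof.* First, the projection is Zariski dense. It fixes no point at infinity of $S$. Otherwise the gradient of a Busemann function would descend to a vector field with positive divergence on the closed manifold $M$. So its Zariski closure lies in no proper parabolic subgroup, and is therefore reductive. By the Karpelevich–Mostow theorem, this closure has a totally geodesic orbit in $S$. Cocompactness forces that orbit to be all of $S$, which gives the density.

We use the following consequence of Auslander's theorem.

> $(*)$ Let $J$ be a closed normal subgroup of a Lie group $\mathcal G$, compact modulo its solvable radical. Suppose that $\mathcal G/J$ is connected, semisimple and centre-free. If a discrete subgroup of $\mathcal G$ projects Zariski densely to each simple factor of $\mathcal G/J$, then its image in $\mathcal G/J$ is discrete.

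Indeed, by [Ra, Theorem 8.24], the closure of its image modulo the radical of $J$ has solvable identity component. This remains true after dividing by the compact group $J/\operatorname{rad}J$. In each simple factor, the projection of that component is normalized by a Zariski dense subgroup, so it is trivial.

Let $L$ be the identity component of the Zariski closure of the group of linear parts of $\Gamma$ on $V$. Passing to a subgroup of finite index, we may assume that the linear parts lie in $L$. By the classification of connected subgroups of $SO_0(d,1)$ [CG], there are two possibilities.

If $L$ is compact modulo its radical, apply $(*)$ with $J=L\ltimes V$.

Otherwise $V=\mathbb R^{k,1}\oplus\mathbb R^{d-k}$ and $L=SO_0(k,1)\times K'$, with $k\ge2$ and $K'\subset SO(d-k)$ compact. Put $J=K'\ltimes V$ and $\Gamma_J=\Gamma\cap J$. By $(*)$, the quotient $\Gamma/\Gamma_J$ is discrete in $SO_0(k,1)\times G_S$. Hence it acts properly on $\mathbb H^k\times S$.

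The group $\Gamma_J$ is discrete and preserves a Euclidean metric on $V$. By Bieberbach's theorem, it acts cocompactly on an affine subspace, whose direction we call $W$. Any two such subspaces are at finite Hausdorff distance from each other, and so are parallel. Since $\Gamma_J$ is normal in $\Gamma$, the space $W$ is $L$-invariant.

Rational cohomological dimension is subadditive in extensions, so
$$d+1+\dim S=\operatorname{cd}_{\mathbb Q}\Gamma\le\dim W+k+\dim S.$$
Hence $W\not\subset\mathbb R^{d-k}$. Invariance under $SO_0(k,1)$ then gives $W\supset\mathbb R^{k,1}$. Therefore $\Gamma$ acts on $V/W$ by Euclidean motions.

The fixed set $U$ of $\Gamma_J$ in $V/W$ is a nonempty $\Gamma$-invariant affine subspace. The preimage in $V$ of a compact subset of $U$ is compact modulo $\Gamma_J$. It follows that $\Gamma/\Gamma_J$ acts properly on $U\times S$, so its image in $\operatorname{Isom}(U)\times G_S$ is discrete. Now apply $(*)$ with $J=\operatorname{Isom}(U)$. ∎

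Let $\Gamma_0$ be the kernel of $\Gamma\to G_S$. By Lemma 6, it acts properly and cocompactly on $V$. It is therefore virtually polycyclic [GK]. By [FG, §1], a subgroup $\Gamma_1\subset\Gamma_0$ of finite index is a cocompact lattice in a connected group $L_1$ of affine maps acting simply transitively on $V$.

The group $L_1$ is unimodular because it has a lattice. It preserves volume because its cocompact subgroup $\Gamma_1$ does. Let $U_1\subset L_1$ be a small compact neighbourhood of $e$. For any $y\in V$, the sets $U_1\gamma y$ with $\gamma\in\Gamma_1$ are disjoint, and they have a common volume independent of $y$. For the Euclidean ball $V_r\subset V$ of radius $r\ge1$, we obtain
$$\sup_{y\in V}\#\{\gamma\in\Gamma_0:\gamma y\in V_r\}\le c\operatorname{vol}(U_1V_r)\le c\,r^{d+1}.\tag{10}$$

The set $B^nC$ projects into $V_{e^{cn}}$ and into a ball of radius $cn$ in $S$. By Lemma 6 and exponential volume growth, the elements counted in (8) lie in at most $e^{cn}$ cosets of $\Gamma_0$. By (10), each coset contributes at most $e^{cn}$ elements. This proves (8) and completes the proof of Theorem C. ∎
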